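# Isometries of lattices and integral conjugacy classes

Claude

*Autonomous unpublished manuscript*

## Introduction

Milnor asked in [M 69] when a quadratic space has an isometry with a prescribed irreducible minimal polynomial. Bayer-Fluckiger [B 13] proved that over a global field this is decided by the completions. Applications, in particular to K3 surfaces, require the integral version.

**Question 1.** Which lattices have an isometry with a given characteristic polynomial?

For even unimodular lattices, this question was raised by Gross and McMullen [GM 02] and answered in [BT 20], [B 20], [B 22] and [Ta 24]; see [Ki 19] for number fields. Other special cases are treated in [BC 19] and [BMS 26]. A characteristic polynomial is the invariant of a semisimple conjugacy class, so the question belongs to a wider one.

**Question 2.** Let $\Delta$ be an arithmetic subgroup of a semisimple group $G$ over a number field $k$. Which semisimple conjugacy classes of $G(\bar k)$ meet $\Delta$?

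We answer Question 2 for simply connected groups of every type, over every number field, and for every $\Delta$ of parahoric level. The answer is simplest for groups over $\mathbf Z$ in the sense of Gross [G 96]. These include the spin groups of the even unimodular lattices and groups of all five exceptional types.

Let $t$ be a representative of a rational class $c$ in the split maximal torus. Let $W(c)$ be the group of elements of the Weyl group that send $t$ to one of its Galois conjugates. We obtain the following Gross–McMullen theorem for all types (th. 6.1).

**Theorem A.** *Let $\mathcal G$ be a simply connected semisimple group over $\mathbf Z$ such that $\mathcal G(\mathbf R)$ has no compact simple factor. Let $\gamma\in\mathcal G(\mathbf R)$ be semisimple, of class $c$, and suppose that the fundamental characters take integer values at $\gamma$. Then $\gamma$ is conjugate in $\mathcal G(\mathbf R)$ to an element of $\mathcal G(\mathbf Z)$ if and only if its invariant in an explicit finite group $\mathrm{Sh}(c)$ is zero. This group vanishes if $W(c)$ lies in no proper reflection subgroup of the Weyl group.*

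In §4 we define *irreducible* classes. For $\mathrm{SL}_n$ and $\mathrm{Spin}_{2n}$, they include the non-central classes with irreducible minimal polynomial. The Hasse principle of [B 13] has the following integral counterpart (th. 4.3 and 5.4).

**Theorem B.** *Let $\Delta$ be any congruence subgroup of a simply connected semisimple group over a number field. An irreducible class that occurs everywhere locally occurs in a group of the genus of $\Delta$.*

Reducible classes and the local problem are both controlled by one fact (th. 2.1), valid for all $p$, including $p=2$.

**Theorem C.** *A bounded element of a simply connected $p$-adic group is conjugate into a given parahoric subgroup if and only if its prime-to-$p$ part is.*

This leads to a necessary and sufficient condition for arbitrary classes (th. 5.1).

Returning to Milnor's question, we prove its Hasse principle for every genus of $\mathbf Z$-lattices (th. 8.1). We also answer it explicitly for indefinite lattices of rank $>2$ whose discriminant group has odd square-free exponent, and in particular for the odd unimodular ones (cor. 8.2 and 8.3). Beyond parahoric level Theorem C is false, and there we give no explicit local criterion.

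Several of the tools come from the theory of the trace formula. The prime-to-$p$ part goes back to Kazhdan [Kaz 84]. For hyperspecial subgroups, Theorem C is close to his descent of orbital integrals and to [K 86], §7; see also [PY 02]. The global arguments use an exact sequence of Kottwitz, whose role for integral points on homogeneous spaces is developed in [CX 09]. The group $\mathrm{Sh}(c)$ is modelled on the obstruction groups of [B 20].

Section 1 collects the results that we quote. Sections 2 and 3 deal with local fields, sections 4 and 5 with number fields, and section 6 with groups over $\mathbf Z$. Sections 7 and 8 treat lattices.

## §1. Conjugacy classes and cohomology

Throughout, $k$ is a number field, and $\Gamma_F$ is the absolute Galois group of a field $F$ of characteristic 0. The letter $G$ denotes a simply connected semisimple group, with centre $Z$.

Let $I$ be a connected reductive group over $F$, and $S$ a maximal $F$-torus of $I$. Let $\pi_1(I)$ be the quotient of $X_*(S)$ by the coroots of $I$. Let $A(F,I)$ be the torsion subgroup of the coinvariants $\pi_1(I)_{\Gamma_F}$.

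**Theorem 1.1** ([K 86], 1.2 and 2.6; [Bo 98], §5). *Let $I$ be connected reductive over $k$. There are maps of pointed sets $\alpha_v:H^1(k_v,I)\to A(k_v,I)$, functorial in $I$ and bijective for finite $v$. A family $(a_v)$, trivial for almost all $v$, comes from $H^1(k,I)$ if and only if $\sum_v\alpha_v(a_v)=0$ in $A(k,I)$.*

For finite $v$ we identify $H^1(k_v,I)$ with $A(k_v,I)$. We call $G$ *indefinite* if each of its $k$-simple factors is non-compact at some infinite place.

**Theorem 1.2** ([PR 94], th. 6.4, 6.6, 6.22 and 7.12). *For finite $v$ we have $H^1(k_v,G)=1$. Classes in $H^1(k,G)$ and in $H^1(k,G/Z)$ are determined by their localizations. If $G$ is indefinite, then $G(k)$ is dense in $G(\mathbf A_f)$.*

By a *class* we mean a Galois-stable conjugacy class of semisimple elements of $G(\bar F)$. Inner forms have the same classes.

**Theorem 1.3** ([St 65], §§6–7; [St 68], 8.1; [K 82], §4).

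(a) *Centralizers of semisimple elements of $G$ are connected.*

(b) *If $G$ is quasi-split, then every class meets $G(F)$.*

(c) *If $G$ is the split group over $\mathbf Z$, the fundamental characters separate semisimple conjugacy classes. The map $\chi:G\to\mathbf A^r$ that they define has a section over $\mathbf Z$, whose values are regular elements.*

Let $\gamma\in G(F)$ be of class $c$, with centralizer $I$. Then $H^1(F,I)$ classifies the pairs $(E,\delta)$, where $E$ is a $G$-torsor and $\delta$ is an $F$-point of class $c$ of the twisted group $\mathrm{Aut}_G(E)$. The pair corresponds to the $I$-torsor $\{e\in E\mid\delta e=e\gamma\}$.

In particular, the $G(F)$-conjugacy classes of elements of $G(F)$ of class $c$ correspond to the kernel of $H^1(F,I)\to H^1(F,G)$. The *invariant* of $g\gamma g^{-1}$ is the class of the cocycle $g^{-1}\sigma(g)$.

In the same way, $H^1(F,I/Z)$ classifies $G/Z$-torsors together with a point of class $c$ in the corresponding twist of $G$.

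## §2. The prime-to-$p$ part

In this section and the next, $F=k_v$ for a finite place $v$, with residue field $\mathbf F$ of characteristic $p$.

Let $\gamma\in G(F)$ be *bounded*, that is, contained in a compact subgroup. The closure of $\langle\gamma\rangle$ is the product of a finite group of order prime to $p$ and a pro-$p$ group. Accordingly $\gamma=su$, and
$$s=\lim_{n\to\infty}\gamma^{p^{n!}}$$
is the *prime-to-$p$ part* of $\gamma$. It commutes with everything that commutes with $\gamma$. Its formation is compatible with conjugation over $\bar F$.

**Theorem 2.1.** *Let $P$ be a parahoric subgroup of $G(F)$, and let $\gamma$ be a bounded element whose prime-to-$p$ part $s$ lies in $P$. Then $h\gamma h^{-1}\in P$ for some $h\in G(F)$ commuting with $s$.*

We first treat finite groups.

**Lemma 2.2.** *Let $M$ be a connected reductive group over $\mathbf F$, and $Q$ a parabolic $\mathbf F$-subgroup. Let $s\in Q(\mathbf F)$ be semisimple, and let $u\in M(\mathbf F)$ be a unipotent element commuting with $s$. Then $huh^{-1}\in Q(\mathbf F)$ for some $h\in M(\mathbf F)$ commuting with $s$.*

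**Proof.** Let $C$ be the identity component of the centralizer of $s$. It is reductive, and contains $s$ and $su$ by [Bor 91], 11.12. Hence $u\in C(\mathbf F)$.

Over $\bar{\mathbf F}$, the element $s$ lies in a maximal torus of $Q$, and $Q$ is the parabolic subgroup attached to a cocharacter of this torus. The torus lies in $C$, so $Q\cap C$ is parabolic in $C$. Therefore $(Q\cap C)(\mathbf F)$ contains a Sylow $p$-subgroup of $C(\mathbf F)$. Since the order of $u$ is a power of $p$, Sylow's theorem gives $h$. ∎

**Proof of th. 2.1.** We use the building of $G$; see [Ti 79], §§2–3. As $G$ is simply connected, the stabilizer $P_z$ of a point $z$ is the parahoric subgroup of the facet containing $z$.

Write $P=P_x$. The bounded element $\gamma$ fixes a point $y$. Then $s$ fixes both $x$ and $y$, so it fixes the segment $[y,x]$ pointwise. Subdivide this segment by points $y=z_0,\dots,z_n=x$ so that each open interval $(z_i,z_{i+1})$ lies in a single facet. The parahoric subgroup $P_i$ of that facet satisfies
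$$s\in P_i\subset P_{z_i}\cap P_{z_{i+1}}.$$
By induction, it is enough to show that if $\gamma\in P_{z_i}$, then an element commuting with $s$ conjugates $\gamma$ into $P_i$.

There is a surjection $P_{z_i}\to M(\mathbf F)$, with $M$ connected reductive, whose kernel $N$ is a pro-$p$ group. The group $P_i$ is the inverse image of $Q(\mathbf F)$ for a parabolic subgroup $Q$. The images of $s$ and $u$ satisfy the hypotheses of lemma 2.2. Lift the element given by that lemma to $h_0\in P_{z_i}$.

The elements $s$ and $h_0sh_0^{-1}$ have the same image in $M(\mathbf F)$, and each generates a complement of $N$ in $N\langle s\rangle$. By the Schur–Zassenhaus theorem, there is $\nu\in N$ with $\nu h_0sh_0^{-1}\nu^{-1}=s$. Set $h=\nu h_0$. Then $h$ commutes with $s$, and the image of $h\gamma h^{-1}$ lies in $Q(\mathbf F)$. ∎

**Corollary 2.3.** *A bounded element is conjugate into $P$ if and only if its prime-to-$p$ part is. An arbitrary element of $G(F)$ is conjugate into $P$ if and only if its semisimple part is.*

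**Proof.** The first assertion follows from th. 2.1, since $P$ is closed. A unipotent element $u$ satisfies $u^{p^n}\to1$. So an element is bounded exactly when its semisimple part is, and the two then have the same prime-to-$p$ part. ∎

The hypothesis on $P$ matters. The matrix $\mathrm{diag}(1+p,(1+p)^{-1})$ has prime-to-$p$ part 1, but it is not conjugate into the principal congruence subgroup of level $p^2$ of $\mathrm{SL}_2(\mathbf Z_p)$.

## §3. Local fields

Let $\gamma\in G(F)$ be bounded and of class $c$, with prime-to-$p$ part $s$. Let $I\subset H$ be the centralizers of $\gamma$ and $s$. Set
$$N=\mathrm{Ker}\,[A(F,I)\to A(F,H)].$$
Let $X(P)\subset A(F,H)$ be the set of invariants of the elements of $P$ that are conjugate to $s$ over $\bar F$. Finding $X(P)$ is a finite problem. Indeed, by the Schur–Zassenhaus theorem, conjugacy classes of order prime to $p$ in $P$ correspond to semisimple conjugacy classes in its finite reductive quotient.

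**Proposition 3.1.** *The set $Y(P)\subset A(F,I)$ of invariants of the elements of $P$ of class $c$ is the inverse image of $X(P)$. In particular, it is a union of cosets of $N$. If $P$ is hyperspecial, it consists of at most one coset.*

**Proof.** Since $H^1(F,G)=1$, every element of $A(F,I)$ is the invariant of some $\gamma'=g\gamma g^{-1}\in G(F)$. The prime-to-$p$ part of $\gamma'$ is $gsg^{-1}$. Its invariant is the image in $A(F,H)$ of the invariant of $\gamma'$. The first assertion now follows from cor. 2.3.

For every root $\alpha$, the number $\alpha(s)$ is a root of unity of order prime to $p$, so $1-\alpha(s)$ is zero or a unit. By [K 86], prop. 7.1, two such elements of a hyperspecial subgroup $P$ that are conjugate over $\bar F$ are conjugate in $P$. Hence $X(P)$ then has at most one element. ∎

## §4. Number fields – the case of an irreducible class

Let $G$ be defined over $k$, let $G^*$ be its quasi-split inner form, and let $c$ be a class. Choose $\gamma_0\in G^*(k)$ of class $c$, with centralizer $I$, and a maximal $k$-torus $S$ of $I$.

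Let $\Lambda=X_*(S)$ be the coroot lattice and $\Lambda'=X_*(S/Z)$ the coweight lattice. Let $\Phi_0$ be the set of roots $\alpha$ with $\alpha(\gamma_0)=1$. Let $W(c)\subset\mathrm{Aut}(\Lambda')$ be generated by the image of $\Gamma_k$ and by the reflections $s_\alpha$ with $\alpha\in\Phi_0$. If $G$ is of inner type, then $W(c)$ lies in the Weyl group $W$, and up to conjugacy it is the group described in the introduction.

**Definition 4.1.** The class $c$ is *irreducible* if $\Lambda\subset\sum_{w\in W(c)}(w-1)\Lambda'$.

We have $(s_\alpha-1)\Lambda'=\mathbf Z\alpha^\vee$. So the definition says that the map
$$\pi_1(I/Z)_{\Gamma_k}\longrightarrow\pi_1(G^*/Z)_{\Gamma_k}=(\Lambda'/\Lambda)_{\Gamma_k}\tag{1}$$
is injective. These Galois modules are unchanged by inner twisting. Hence the condition can be tested on any rational element of class $c$, in any inner form.

**Lemma 4.2.** *If $G$ is of inner type and $W(c)$ lies in no proper reflection subgroup of $W$, then $c$ is irreducible.*

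**Proof.** Let $\kappa:\Lambda'\to\mathbf Q/\mathbf Z$ vanish on all the groups $(w-1)\Lambda'$ with $w\in W(c)$. Then $W(c)$ fixes $\kappa$. Now $\kappa$ is a point of the rational span of the roots modulo the root lattice. Its stabilizer in $W$ is therefore the image of a point stabilizer in the affine Weyl group, and is generated by reflections. So this stabilizer is $W$, and $\kappa$ vanishes on every coroot. ∎

**Examples.** For $\mathrm{SL}_n$, the lemma applies whenever the minimal polynomial is irreducible.

For $\mathrm{Spin}(q)$ with $\dim q=2n$, suppose that the minimal polynomial in the vector representation is irreducible of degree $>1$. Then $W(c)$ is transitive on the vectors $\pm e_i\in\Lambda'$. Their differences generate $\Lambda$, so $c$ is irreducible.

Let $K=\prod K_v$ be a compact open subgroup of $G(\mathbf A_f)$, and set $\Delta=G(k)\cap K$. The *genus* of $\Delta$ consists of the groups $G(k)\cap gKg^{-1}$ with $g\in(G/Z)(\mathbf A_f)$.

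**Theorem 4.3.** *Let $c$ be irreducible. Suppose that there is an element $\gamma_v$ of class $c$ in $K_v$ for every finite $v$, and in $G(k_v)$ for every infinite $v$. Then $c$ meets a group of the genus of $\Delta$.*

**Proof.** Let $\xi\in H^1(k,G^*/Z)$ define $G$. For almost all $v$, Lang's theorem gives a trivialization of $\xi$ over the integers of $k_v$, under which $\gamma_0$ corresponds to an element of $K_v$. For these $v$ we replace $\gamma_v$ by that element.

The pairs $(\xi_v,\gamma_v)$ then define classes $b_v\in H^1(k_v,I/Z)$, almost all trivial, with images $\xi_v$. By th. 1.1, the image of $\sum\alpha_v(b_v)$ under (1) is $\sum\alpha_v(\xi_v)=0$. Since (1) is injective, $\sum\alpha_v(b_v)=0$. So $(b_v)$ comes from some $b\in H^1(k,I/Z)$.

By th. 1.2, the image of $b$ is $\xi$. Thus $b$ defines an element $\gamma\in G(k)$ that is conjugate to $\gamma_v$ under $(G/Z)(k_v)$ for every $v$. As $\gamma\in K_v$ for almost all $v$, we get $\gamma\in gKg^{-1}$ for some $g\in(G/Z)(\mathbf A_f)$. ∎

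The same proof applies if $K$ is not a product, provided $(\gamma_v)_{v\nmid\infty}\in K$. One simply leaves $\gamma_v$ unchanged at the finitely many places involved.

## §5. A necessary and sufficient condition

Assume now that each $K_v=P_v$ is parahoric, and let $c$ be any class. If $c$ meets $\Delta$, then it contains an element $\gamma\in G(k)$ that is bounded at all finite places. The existence of such a $\gamma$ is a rational question, answered in [K 86], §6. We fix one, and let $I$, $S$, $\Lambda$ and $\Phi_0$ refer to it.

For finite $v$, let $H_v$, $N_v$ and $Y_v=Y(P_v)$ be the objects of §3. Define
$$\mathrm{Sh}(c)=A(k,I)\Big/\sum_{v\nmid\infty}\mathrm{Im}(N_v).$$

This group is read off from the root system. We have $\pi_1(I)=\Lambda/\langle\Phi_0^\vee\rangle$. Choose a place of $\bar k$ above $v$. The roots of $H_v$ form the set
$$\Phi_v=\{\alpha\mid\alpha(\gamma)\equiv1\bmod v\}.$$
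Hence *$N_v$ consists of the torsion elements of $(\Lambda/\langle\Phi_0^\vee\rangle)_{\Gamma_{k_v}}$ that are represented by elements of $\langle\Phi_v^\vee\rangle$.* In particular, $N_v=0$ unless $v$ divides $\prod_{\alpha\notin\Phi_0}(\alpha(\gamma)-1)$.

Let $\bar Y_v$ be the image of $Y_v$ in $\mathrm{Sh}(c)$. By prop. 3.1, it has at most one element if $P_v$ is hyperspecial, and it equals $\{0\}$ for almost all $v$.

For each infinite $v$, let $\gamma_v\in G(k_v)$ be of class $c$, with invariant $a_v$.

**Theorem 5.1.** *The following are equivalent.*

(i) *There is $\delta\in G(k)$ of class $c$ which is $G(k_v)$-conjugate to $\gamma_v$ for all infinite $v$, and $G(k_v)$-conjugate into $P_v$ for all finite $v$.*

(ii) *In $\mathrm{Sh}(c)$, we have*
$$0\in\sum_{v\mid\infty}\alpha_v(a_v)+\sum_{v\nmid\infty}\bar Y_v.$$

*If $G$ is indefinite, then $\delta$ can be taken in $\Delta$.*

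**Proof.** Suppose (i). The local invariants of $\delta$ are the $a_v$ at the infinite places, and lie in $Y_v$ at the finite ones. Their sum is zero by th. 1.1, which gives (ii).

Suppose (ii). Choose $a_v\in Y_v$ for finite $v$, almost all zero, so that $\sum_v\alpha_v(a_v)$ lies in $\sum\mathrm{Im}(N_v)$. By prop. 3.1 we have $Y_v+N_v=Y_v$. We can therefore modify finitely many $a_v$ so that the sum is zero in $A(k,I)$.

By th. 1.1, the family $(a_v)$ comes from some $a\in H^1(k,I)$. The image of $a$ in $H^1(k,G)$ is locally trivial, hence trivial. So $a$ is the invariant of an element $\delta$ as in (i).

Finally, write $\delta\in g_vP_vg_v^{-1}$, with $g_v=1$ for almost all $v$. If $G$ is indefinite, there is $g\in G(k)$ with $g\in g_vP_v$ for all finite $v$. Then $g^{-1}\delta g\in\Delta$. ∎

The last step, together with cor. 2.3, also handles elements that are not semisimple.

**Corollary 5.2.** *If $G$ is indefinite, an element of $G(k)$ is $G(k)$-conjugate into $\Delta$ if and only if its semisimple part is.*

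We now show that the obstruction vanishes for irreducible classes.

**Proposition 5.3.** *Suppose that $G$ is of inner type, and that the narrow class number of $k$ is prime to the order of $Z$. If $c$ is irreducible, then $\mathrm{Sh}(c)=0$.*

**Proof.** Take a character of $\mathrm{Sh}(c)$, and extend it to a character of $\pi_1(I)_{\Gamma_k}$. We obtain a $W(c)$-invariant homomorphism $\kappa:\Lambda\to\mathbf Q/\mathbf Z$ that vanishes on $\Phi_0^\vee$ and on each $N_v$.

For $w\in W(c)\subset W$ we have $(w-1)\Lambda'\subset\Lambda$. Set
$$\theta_w(\lambda)=\kappa((w-1)\lambda),\qquad\lambda\in\Lambda'.$$
Since $\kappa$ is invariant, $\theta_w$ vanishes on $\Lambda$. The identity $ww'-1=w(w'-1)+(w-1)$ shows that
$$\theta:W(c)\to\mathrm{Hom}(\Lambda'/\Lambda,\mathbf Q/\mathbf Z)$$
is a homomorphism. It kills $s_\alpha$ for $\alpha\in\Phi_0$.

We claim that the composite of $\theta$ with $\Gamma_k\to W(c)$ is unramified at every finite place $v$. Let $w$ be the image of an element of the inertia group at $v$, and let $s\in S(k_v)$ be the prime-to-$p$ part of $\gamma$. The values of the characters of $S$ at $s$ are roots of unity of order prime to $p$, so they are fixed by inertia. As $s$ is rational over $k_v$, it follows that $w(s)=s$.

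Since $H_v$ is connected, $w$ is a product of reflections in roots of $\Phi_v$. Hence $(w-1)\lambda\in\langle\Phi_v^\vee\rangle$ for all $\lambda\in\Lambda'$. If $n\lambda\in\Lambda$, then $n(w-1)\lambda=(w-1)(n\lambda)$ is zero in the coinvariants under $\Gamma_{k_v}$. So $(w-1)\lambda$ represents an element of $N_v$, and $\theta_w=0$. This proves the claim.

By class field theory and the hypothesis on $k$, the homomorphism $\theta$ is trivial. Thus $\kappa$ vanishes on $(w-1)\Lambda'$ for all $w\in W(c)$. As $c$ is irreducible, $\kappa=0$. ∎

**Theorem 5.4.** *Let $G$ and $k$ be as in prop. 5.3, with $G$ indefinite. Let $c$ be an irreducible class that meets every $P_v$, and let $\gamma_v\in G(k_v)$ be of class $c$ for each infinite $v$. Then $\Delta$ contains an element that is $G(k_v)$-conjugate to $\gamma_v$ for every infinite $v$.*

**Proof.** Th. 4.3 provides $\gamma\in G(k)$ of class $c$, bounded at all finite places. The sets $Y_v$ are non-empty by hypothesis, and $\mathrm{Sh}(c)=0$ by prop. 5.3. Now apply th. 5.1. ∎

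The hypothesis on $k$ always holds for $k=\mathbf Q$, and it holds over every number field for $G_2$, $F_4$ and $E_8$. Its purpose is to exclude selectivity in the sense of [CF 99].

## §6. Groups over $\mathbf Z$

Let $\mathcal G$ be a simply connected semisimple group scheme over $\mathbf Z$, and let $G_0$ be the split group of the same type.

Since $\mathrm{Spec}\,\mathbf Z$ has no non-trivial connected finite étale cover, $\mathcal G$ is an inner form of $G_0$. The centre of $G_0$ is a product of groups $\mu_n$, and $H^2_{\rm fppf}(\mathbf Z,\mu_n)=0$ because the Picard and Brauer groups of $\mathbf Z$ vanish. Hence $\mathcal G=\mathrm{Aut}_{G_0}(E)$ for a $G_0$-torsor $E$ over $\mathbf Z$. By Lang's theorem, $E$ is trivial over each $\mathbf Z_p$.

Let $\gamma\in\mathcal G(\mathbf R)$ be semisimple, of class $c$, with $\chi(\gamma)\in\mathbf Z^r$. The section of th. 1.3 (c) gives an element of $G_0(\mathbf Z)$ above $\chi(\gamma)$. Let $\gamma_0\in G_0(\mathbf Q)$ be its semisimple part, with centralizer $I$. We form $\mathrm{Sh}(c)$ using $\gamma_0$.

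The pair $(E_{\mathbf R},\gamma)$ defines a class $a_\infty\in H^1(\mathbf R,I)$. Let $\mathrm{ob}(\gamma)$ be the image of $\alpha_\infty(a_\infty)$ in $\mathrm{Sh}(c)$.

**Theorem 6.1.** *The following are equivalent.*

(i) *The element $\gamma$ is $\mathcal G(\mathbf R)$-conjugate to some $\delta\in\mathcal G(\mathbf Q)$ which is $\mathcal G(\mathbf Q_p)$-conjugate into $\mathcal G(\mathbf Z_p)$ for every $p$.*

(ii) $\mathrm{ob}(\gamma)=0$.

*Both hold if $c$ is irreducible. If $\mathcal G$ is indefinite, then $\delta$ can be taken in $\mathcal G(\mathbf Z)$.*

**Proof.** By cor. 2.3, the element $\gamma_0$ is conjugate into $G_0(\mathbf Z_p)$. So prop. 3.1 gives $Y(G_0(\mathbf Z_p))=N_p$. As $E$ is trivial over $\mathbf Z_p$, an element $\delta\in\mathcal G(\mathbf Q_p)$ of class $c$ is conjugate into $\mathcal G(\mathbf Z_p)$ if and only if the class of $(E,\delta)$ lies in $N_p$.

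Suppose that $a\in H^1(\mathbf Q,I)$ has real component $a_\infty$. By th. 1.2, its $G_0$-torsor is $E_{\mathbf Q}$, so it defines an element $\delta\in\mathcal G(\mathbf Q)$ that is $\mathcal G(\mathbf R)$-conjugate to $\gamma$.

Thus (i) holds if and only if some $a\in H^1(\mathbf Q,I)$ has real component $a_\infty$ and $p$-component in $N_p$ for every $p$. By th. 1.1, this is equivalent to (ii). The remaining assertions follow from prop. 5.3 and from the last step in the proof of th. 5.1. ∎

Together with lemma 4.2, this proves Theorem A.

For $\mathrm{Spin}_{2n}$, the half-spin characters $\chi_\pm$ and the characteristic polynomial $F$ are related by
$$(\chi_++\chi_-)^2=F(-1),\qquad(\chi_+-\chi_-)^2=(-1)^nF(1).$$
So the integrality of $\chi$ takes the place of the square conditions of [GM 02].

**Example 6.2.** The obstruction already occurs for $G_2$. Let $\mathcal G$ be the automorphism group of Coxeter's order of octonions, so that $\mathcal G(\mathbf R)$ is compact (see [G 96]). Let $\alpha$ and $\beta$ be the short and the long simple root. Let $c$ be the class of the element $t$ with $\alpha(t)=1$ and $\beta(t)=\zeta_6$. Its characteristic polynomial in dimension 7 is $(X-1)^3(X^2-X+1)^2$.

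The group $I$ contains a rational regular unipotent element, so it is quasi-split. It is the unitary group $U(1,1)$ of $\mathbf Q(\sqrt{-3})$. We have $\pi_1(I)=\Lambda/\mathbf Z\alpha^\vee\simeq\mathbf Z$, and $A(\mathbf Q,I)=\mathbf Z/2$.

Only $p=3$ has $\Phi_p\ne\Phi_0$. The new roots are $\pm(3\alpha+2\beta)$, with coroots $\pm(\alpha^\vee+2\beta^\vee)$. These vanish in $\mathbf Z/2$, so $\mathrm{Sh}(c)=\mathbf Z/2$.

In $\mathcal G(\mathbf R)$ the centralizer is the unitary group of a definite hermitian form. Its determinant has the opposite sign to that of a form of signature $(1,1)$, so $\mathrm{ob}\neq0$. Therefore $c$ does not meet $\mathcal G(\mathbf Z)$. However, $c$ meets every $\mathcal G(\mathbf Z_p)$. It also meets $\mathcal G(\mathbf Q)$, since the real invariant can be cancelled by the non-trivial element of $H^1(\mathbf Q_3,I)$.

## §7. Lattices over $p$-adic integers

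An isometry need not lift to the spin group, so we apply the idea of §2 directly to lattices.

A *lattice* is a free module $L$ of finite rank over $\mathbf Z$ or $\mathbf Z_p$, with an integral symmetric bilinear form $b$ of non-zero determinant. It is *even* if every $b(x,x)$ is divisible by 2. We write $L^\sharp$ for its dual. If $pL^\sharp\subset L$, then
$$D_0(L)=L/pL^\sharp\quad\text{and}\quad D_1(L)=L^\sharp/L$$
carry non-degenerate forms over $\mathbf F_p$, induced by $b$ and $pb$.

Let $f\in\mathbf Z_p[X]$ be monic, separable and symmetric, with $f(1)f(-1)\ne0$. Here *symmetric* means $f(X)=X^{\deg f}f(X^{-1})$. From now on $F$ denotes the polynomial $f^m$. An *$F$-isometry* is a semisimple isometry with characteristic polynomial $F$.

**Theorem 7.1** ([B 13], 3.5, 4.3 and 7.1). *A quadratic space over $\mathbf Q_p$ has an $F$-isometry if and only if it has dimension $\deg F$, has determinant $F(1)F(-1)$ modulo squares, and is hyperbolic in case $f$ has no symmetric irreducible factor.*

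The reduction of $f$ modulo $p$ is a product of powers of coprime polynomials $\pi$ of three kinds:

- $X\pm1$;
- irreducible symmetric polynomials of even degree;
- products $\psi\psi^*$, where $\psi$ is irreducible and differs from its monic reciprocal $\psi^*$.

Hensel's lemma gives a factorization $f=\prod f_\pi$, where $f_\pi$ is symmetric and reduces to a power of $\pi$. Set $F_\pi=f_\pi^m$.

**Theorem 7.2.** *Let $L$ be a $\mathbf Z_p$-lattice with $pL^\sharp\subset L$, and suppose that $L$ is unimodular if $p=2$. Then $L$ has an $F$-isometry if and only if it is an orthogonal sum of lattices $L_\pi$ with the following properties.*

(a) *The space $V_\pi=L_\pi\otimes\mathbf Q_p$ satisfies the conditions of th. 7.1 for $F_\pi$.*

(b) *If $\pi\ne X\pm1$, then $L_\pi$ is even and $\dim D_1(L_\pi)=j\deg\pi$ for an integer $j$. If moreover $\pi$ is irreducible, then $D_1(L_\pi)$ is hyperbolic exactly when $j$ is even.*

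(c) *If $p=2$ and $L_{X+1}$ is even, then $v_2(F(-1))$ is even.*

The proof requires two lemmas.

**Lemma 7.3.** *Let $p$ be odd, and let $D$ be a quadratic space over $\mathbf F_p$ with an isometry of characteristic polynomial $\pi^j$.*

(i) *If $\pi=\psi\psi^*$ and $j\ge1$, then $D$ has a stable totally isotropic subspace of dimension $\deg\psi$.*

(ii) *If $\pi$ is irreducible of even degree, then $D$ is hyperbolic exactly when $j$ is even. If $j\ge2$, then $D$ has a stable totally isotropic subspace of dimension $\deg\pi$.*

(iii) *If $\pi=X\pm1$ and $D$ is isotropic, then $D$ has a stable isotropic line.*

**Proof.** For (i), take a simple submodule of the $\psi$-primary component.

In (ii), let $\deg\pi=2d$, let $x$ be a root of $\pi$, and set $y=x+x^{-1}$. Then $y^2-4$ is a non-square in $\mathbf F_{p^d}$. So its norm $(-1)^d\pi(1)\pi(-1)$ is a non-square in $\mathbf F_p$. The discriminant of $D$ is the $j$-th power of this norm, by [B 13], 5.2. This gives the first assertion.

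In (ii) and (iii), write the isometry as $su$, with $s$ semisimple and $u$ unipotent. Then $D$ is a hermitian, respectively quadratic, space of dimension $j$ over the field $\mathbf F_p[s]$. Under the stated hypotheses it is isotropic. Its number of isotropic lines is either 2 or the index of a parabolic subgroup, and so is prime to $p$. Hence $u$ fixes one of these lines. ∎

Let $t$ be an isometry of a quadratic space over $\mathbf Q_p$ whose characteristic polynomial has coefficients in $\mathbf Z_p$. Let $M$ be maximal among the $t$-stable integral lattices. Then $pM^\sharp\subset M$. Indeed, if $M^\sharp/M$ had exponent $p^n$ with $n\ge2$, then $M+p^{n-1}M^\sharp$ would be a larger $t$-stable integral lattice.

**Lemma 7.4.** *Let $V$ be a non-zero quadratic space of even dimension over $\mathbf Q_2$, whose determinant has even valuation. Let $t\in SO(V)$ have integral characteristic polynomial, congruent to a power of $X+1$ modulo 2. Then $t$ preserves a unimodular lattice. It preserves an odd unimodular lattice unless $V\simeq\langle2,6\rangle$, in which case $V$ contains none.*

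**Proof.** Take $M$ as above. The element $t$ acts on $D_1(M)$ with order a power of 2. The map $x\mapsto2b(x,x)\bmod2$ is linear on $D_1(M)$. If its kernel were non-zero, it would contain a non-zero vector fixed by $t$, and adjoining this vector would enlarge $M$. So $\dim D_1(M)\le1$. The condition on the determinant makes this dimension even, hence $M$ is unimodular.

Suppose that $M$ is even, and consider the quadratic form $b(x,x)/2$ on $M/2M$.

If the rank is $2n\geq4$, this form has $(2^n\mp1)(2^{n-1}\pm1)$ non-trivial zeros. This number is odd, so $t$ fixes one of them. If the rank is 2 and $M$ is hyperbolic, then $t$ preserves both isotropic lines, since $\det t=1$; again it fixes a zero. In the remaining case $V\simeq\langle2,6\rangle$, and $V$ represents no unit.

Let $x\in M$ lift a fixed non-trivial zero, and set $M_x=\{y\in M\mid b(x,y)\in2\mathbf Z_2\}$. Choose $y\in M\setminus M_x$. The three unimodular lattices containing $M_x$ are obtained by adjoining $y$, $x/2$ or $x/2+y$. Exactly one of these vectors has odd norm. So exactly one of the three lattices is odd, and $t$ preserves it. ∎

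**Proof of th. 7.2.** We use the classification of $p$-adic lattices ([O'M 73], §§92–93) in the following form.

- For odd $p$ and $pM^\sharp\subset M$, the Witt classes of $D_0(M)$ and $D_1(M)$ depend only on the ambient space. This space and $\dim D_1(M)$ determine $M$ up to isometry.
- A unimodular $\mathbf Z_2$-lattice is determined by its space and its parity. An even one is determined by its rank and determinant.

We also use [BT 20], §8. Suppose that $V$ contains an even unimodular $\mathbf Z_2$-lattice, and that $t\in SO(V)$ preserves a unimodular lattice. Then $t$ preserves an even unimodular lattice if and only if its spinor norm has even valuation. By Zassenhaus' formula, the spinor norm of an $F_\pi$-isometry is $F_\pi(-1)$. Note that $v_2(F_{X+1}(-1))=v_2(F(-1))$.

Suppose first that $t$ is an $F$-isometry of $L$. The lattices $L_\pi=\mathrm{Ker}\,F_\pi(t)$ are the images of self-adjoint idempotents of $\mathbf Z_p[t]$, so $L$ is their orthogonal sum. Condition (a) is clear, and (c) follows from the result just quoted.

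If $\pi\ne X\pm1$, every $x\in L_\pi$ can be written $x=y-ty$ with $y\in L_\pi$. Then $b(x,x)=2b(y,y)-2b(ty,y)$, so $L_\pi$ is even. The characteristic polynomial of $t$ on $D_1(L_\pi)$ is a power of $\pi$. With lemma 7.3 (ii), this gives (b).

Conversely, assume (a), (b) and (c). We show that each $L_\pi$ has an $F_\pi$-isometry. By (a), the space $V_\pi$ has one; call it $t$.

*Case 1: $p$ is odd.* Let $M\subset V_\pi$ be $t$-stable, with $pM^\sharp\subset M\subset M^\sharp$. We can modify $M$ in two ways, both of which preserve these properties.

- If $U\subset D_1(M)$ is stable and totally isotropic, replace $M$ by the inverse image of $U$. This lowers $\dim D_1$ by $2\dim U$.
- If $U\subset D_0(M)$ is stable and totally isotropic, replace $M$ by the inverse image of $U^\perp$. This lowers $\dim D_0$ by $2\dim U$.

Suppose that $M\not\simeq L_\pi$. Then $\dim D_i(M)>\dim D_i(L_\pi)$ for $i=0$ or $i=1$. These two spaces have the same Witt class, so $D_i(M)$ is isotropic and the difference of the dimensions is even. By (b) and lemma 7.3 (ii), this difference is divisible by $\deg\pi$ if $\pi=\psi\psi^*$, and by $2\deg\pi$ if $\pi$ is irreducible of even degree.

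In each case, lemma 7.3 provides a subspace $U$ that reduces the difference without making it negative. After finitely many steps we have $M\simeq L_\pi$.

*Case 2: $p=2$ and $\pi\ne X+1$.* Let $R=\mathbf Z_2[X]/(f_\pi)$, with the involution $\bar X=X^{-1}$. Set $Y=X+X^{-1}$ and $R_0=\mathbf Z_2[Y]$. Since $R_0$ is monogenic, the $R_0$-module $\mathrm{Hom}(R_0,\mathbf Z_2)$ is free, with a generator $\ell$.

In the $R_0$-basis $1,X$ of $R$, the form $x\bar y+\bar xy$ has determinant $4-Y^2$, which is a unit. So $\ell(x\bar y+\bar xy)$ makes $R$ an even unimodular lattice, on which $X$ acts as an isometry. The lattice $R^m$ has the same rank and determinant as $L_\pi$, hence is isometric to it.

*Case 3: $p=2$ and $\pi=X+1$.* If $L_\pi$ is odd, then $t$ preserves an odd unimodular lattice by lemma 7.4. If $L_\pi$ is even, then $t$ preserves an even unimodular lattice by lemma 7.4, condition (c) and the result of [BT 20]. In both cases this lattice is isometric to $L_\pi$. ∎

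## §8. Milnor's question over $\mathbf Z$

Let $f\in\mathbf Z[X]$ be monic, symmetric and irreducible of even degree, and let $F=f^m$. For a lattice $L$ of rank $\deg F$, an $F$-isometry is the same as an isometry with minimal polynomial $f$.

**Theorem 8.1.** *Let $L$ be any lattice over $\mathbf Z$. Some lattice in the genus of $L$ has an $F$-isometry if and only if $L\otimes\mathbf R$ and all the $L\otimes\mathbf Z_p$ have one.*

**Proof.** Only sufficiency needs proof. Let $K=\mathbf Q[X]/(f)$, and let $K_0$ be the fixed field of $X\mapsto X^{-1}$.

Fix a non-degenerate hermitian form $h_0$ on $K^m$. By [M 69], §1, the local isometries are given by multiplication by $X$ on trace forms $\mathrm{Tr}\circ h_v$, where $h_v$ is a hermitian form of rank $m$ over $K\otimes\mathbf Q_v$. For almost all $p$, the form $\mathrm{Tr}\circ h_0$ on $O_K^m\otimes\mathbf Z_p$ is unimodular with the same determinant as $L$, hence isometric to $L\otimes\mathbf Z_p$. For these $p$ we take $h_p=h_0$.

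For a place $w$ of $K_0$ above $v$, define $\epsilon_w\in\mathbf Z/2$ to be zero if and only if $\det h_v/\det h_0$ is a norm from $K$ at $w$. The Hasse invariants of $\mathrm{Tr}\circ h_v$ and $\mathrm{Tr}\circ h_0$ at $v$ differ by $\sum_{w\mid v}\epsilon_w$. For finite $v$ this follows from [M 69], th. 2.7. For the real place it holds because changing one sign of $h_v$ changes the number of negative squares by 2.

The forms $\mathrm{Tr}\circ h_v$ are the localizations of $L\otimes\mathbf Q$, so Hilbert reciprocity gives $\sum_w\epsilon_w=0$. Hence there is a hermitian form $h$ on $K^m$ with localizations $h_v$ ([Sch 85], ch. 10, §6).

For every $p$, the space $(K^m,\mathrm{Tr}\circ h)\otimes\mathbf Q_p$ contains an $X$-stable lattice isometric to $L\otimes\mathbf Z_p$. For almost all $p$ we can take $O_K^m\otimes\mathbf Z_p$. These local lattices determine the required lattice over $\mathbf Z$. ∎

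Let $2\sigma$ be the number of roots of $F$ off the unit circle. A signature $(r,s)$ satisfies the *signature condition* if $r,s\ge\sigma$ and $r\equiv s\equiv\sigma\pmod2$. By [B 13], 8.2, this is the condition for an $F$-isometry to exist over $\mathbf R$.

**Corollary 8.2.** *Let $L$ be an indefinite lattice of rank $\deg F>2$ such that $L^\sharp/L$ has odd square-free exponent. Then $L$ has an isometry with minimal polynomial $f$ if and only if*

(i) *the signature condition holds;*

(ii) *$\det L=F(1)F(-1)$ modulo squares;*

(iii) *the conditions of th. 7.2 hold for the primes dividing $2f(1)f(-1)\det L$.*

**Proof.** At the remaining primes, th. 7.2 applies with $L_\pi$ unimodular of determinant $F_\pi(1)F_\pi(-1)$.

For odd $p$, the lattice $L\otimes\mathbf Z_p$ has a Jordan component of rank $\ge2$. For $p=2$, it is unimodular of rank $\geq 4$. So all the local spinor norm groups contain the units. As $L$ is indefinite, its genus has a single class ([O'M 73], §§102 and 104). Now apply th. 8.1. ∎

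We make this explicit for the odd unimodular lattice $I_{r,s}$. Let $F_+$ be the factor $F_{X+1}$ of $F$ over $\mathbf Z_2$.

**Corollary 8.3.** *Let $r,s>0$ with $r+s=\deg F>2$. Then $I_{r,s}$ has an isometry with minimal polynomial $f$ if and only if*

(i) *the signature condition holds;*

(ii) *$|F(1)|$ and $|F(-1)|$ are both squares, or both twice squares;*

(iii) *$f(1)$ is even;*

(iv) *if $F_+$ has no symmetric irreducible factor, then $r\equiv s\pmod8$;*

(v) *if $F_+$ has degree 2 and defines the unramified quadratic extension of $\mathbf Q_2$, then $r\not\equiv s\pmod8$.*

**Proof.** Under (i), the sign of $F(1)F(-1)$ is $(-1)^s$. Given the determinant condition, th. 7.2 at an odd prime $p$ says that $v_p(F(1))$ and $v_p(F(-1))$ are even. So the determinant condition and the conditions at odd primes together amount to (ii).

Let $p=2$ and $V=I_{r,s}\otimes\mathbf Q_2$. The lattices $L_\pi$ with $\pi\ne X+1$ must be the even lattices constructed in Case 2 of the proof of th. 7.2. Let $V'$ be the sum of their spaces. The remaining lattice $L_{X+1}$ must be odd. In particular it is non-zero, which is condition (iii).

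It remains to find a space $V_+$ that satisfies th. 7.1 for $F_+$ and $V_+\perp V'\simeq V$, and that contains an odd unimodular lattice. By lemma 7.4, the last requirement means $V_+\not\simeq\langle2,6\rangle$.

The space $V$ contains an even unimodular lattice if and only if $r\equiv s\pmod8$. Indeed, such a lattice is the 2-adic completion of an even unimodular $\mathbf Z$-lattice of signature $(r,s)$, and conversely any such $\mathbf Z$-lattice is rationally isometric to $I_{r,s}$.

Suppose that $F_+$ has no symmetric irreducible factor. Then $V_+$ must be hyperbolic. The relation $V_+\perp V'\simeq V$ then holds exactly when $V$ contains an even unimodular lattice. This is (iv).

Otherwise, there are two spaces of dimension $\deg F_+$ and determinant $F_+(1)F_+(-1)$. Both satisfy th. 7.1, and exactly one satisfies $V_+\perp V'\simeq V$. That one is $\langle2,6\rangle$ precisely when $F_+$ is as in (v) and $V$ contains an even unimodular lattice. This is the case excluded by (v). ∎
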